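\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=3.2cm]{geometry}

\numberwithin{equation}{subsection}
\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\setlist[enumerate]{label=(\textit{\roman*})}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Col}{\mathscr{C}}
\newcommand{\XX}{\mathsf{X}}
\newcommand{\xx}{\mathsf{x}}
\newcommand{\FF}{\mathsf{F}}
\newcommand{\Ser}[1]{#1\langle\!\langle\XX\rangle\!\rangle}
\newcommand{\MN}[2]{#1(\!(#2)\!)}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dep}{\operatorname{dp}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\synt}{\operatorname{synt}}
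\newcommand{\Test}{\operatorname{Test}}
\newcommand{\Rel}{\operatorname{Rel}}

\title[Bud generating systems and Milnor invariants]
{Bud generating systems, \\ series on ordered groups, \\
and the vanishing of Milnor invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that one can decide whether all the Milnor invariants of a link
vanish. More generally, one can decide whether a finitely presented group
has the same lower central quotients as a free group, and whether its
Malcev completion or its pro-$p$ completion is free. These results come
from an algorithm recognizing the relations satisfied by the solution of a
nonsingular system of equations in the Malcev completion of a free group.
The solution is described by a bud generating system, and its derivatives
are described by bud generating systems whose ground operad is a group. By
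refining the colors of the latter, we obtain a finite certificate for each
true relation.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The Milnor invariants of a link~\cite{Mil57} are the higher analogues of
its linking numbers. They are indexed by sequences of components, of any
length, and they are invariant under concordance~\cite{Sta65,Cas75}. Their
simultaneous vanishing is thus a basic necessary condition for a link to
be slice. Each of them can be computed from a diagram, so that a nonzero
invariant, if there is one, is eventually found. When they all vanish,
this computation never ends. The problem considered here is to decide in
finite time which case occurs.
\smallbreak

This is a problem about groups. The invariants all vanish if and only if
the group of the link has the same lower central quotients as a free
group. The residually nilpotent groups with this property are the parafree
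groups of Baumslag~\cite{Bau67,BR15}. Several sufficient conditions are
known. By Stallings' theorem~\cite{Sta65}, it is enough that $H_1$ is free
abelian and $H_2$ is zero. For a link with $k$ components, it is enough
that its group maps onto a free group of rank $k$, a condition which is
decidable by the work of Razborov~\cite{Raz84}. It is also enough that the
link is concordant to a fusion of a boundary link; the converse has been
conjectured (see~\cite{CT14}), and nothing below depends on it. To our
knowledge, no algorithm was known for the property itself. Its closest
relatives are undecidable: one cannot recognize from a presentation
whether a group is free~\cite{Rab58}, nor whether its profinite completion
is free, or even trivial~\cite{BW15}.
\smallbreak

Our tools can be phrased in the language of combinatorial generation. The bud generating systems
of Giraudo~\cite{Gir19} are grammars whose rules are elements of an
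arbitrary operad, decorated with colors. The colors decide which rules can
be composed, and the syntactic series of the system is the sum of the
evaluations of its syntax trees. The two cases appearing here amount to
weighted context-free grammars and weighted automata. Over the associative operad,
a bud generating system produces the series whose coefficients give the
Milnor invariants. Over a group, seen as an operad concentrated in arity
one, bud generating systems produce the derivatives of these series. New
colors then cut the derivatives into slices, of which only finitely many
need to be examined.
\smallbreak

The main result, Theorem~\ref{thm:main}, is as follows. A system of $m$
equations in $m$ unknowns over a free group, with nonsingular matrix of
exponent sums, has a unique solution in the Malcev completion. We show
that one can decide whether this solution satisfies a further given
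equation. It follows that the freeness of the lower central quotients, of
the Malcev completion, and of the pro-$p$ completion of a finitely
presented group is decidable (Theorem~\ref{thm:groups}), and that every
finitely generated parafree group has a solvable word problem
(Proposition~\ref{prop:parafree}). For links, the vanishing of all the
Milnor invariants is decidable, and the length of the first nonzero one is
bounded by a computable function of the size of a diagram
(Theorem~\ref{thm:links}). We obtain no closed form for this bound.
\smallbreak

The proof attaches to each derivative a sequence of integers
$\nu_1, \nu_2, \dots$, where $\nu_c$ is an order of vanishing twisted by
the free nilpotent group of class $c$. If a relation first fails in a very
large degree, these integers have to drop over a computable range of
values of $c$. The slices show that they are constant over this range,
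provided that finitely many auxiliary relations hold. Applying the
argument to the first of these relations that fails gives a contradiction.
\smallbreak

Several ingredients have known sources. Solving equations in completions
of free groups is the basis of Levine's algebraic closure~\cite{Lev89},
and the rational formula for the derivatives of a solution is the one
behind the Magnus representation of homology cylinders~\cite{Sak08}.
Induction along successive morphisms to $\mathbb{Z}$ goes back to
Hughes~\cite{Hug70,DHS04}; see~\cite{Jai21} for the approximation of the
resulting skew fields through quotients of the group. Rational
Malcev--Neumann series without cancellation are studied, for free groups,
in~\cite{LR18}. Harju and Karhum\"aki~\cite{HK91} used linear algebra over
such series to compare automata. The dimension count in
Proposition~\ref{prop:lower} is Tamari's argument for the Ore
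condition~\cite{Tam54}. Finally, finite sets of relations which justify
one another are a classical device in equivalence problems for grammars
(see~\cite{Sen01}).
\smallbreak

The text has five sections. Section~\ref{sec:equations} presents systems
of equations, their solutions, and their derivatives.
Section~\ref{sec:orders} defines the twisted orders and bounds them from
both sides. Section~\ref{sec:positive} develops positive bud generating
systems, and Section~\ref{sec:decision} contains the algorithms. The
examples are gathered in Section~\ref{sec:examples}, and footnotes point
to them.

\subsubsection*{General notations and conventions}
The lower central series of a group $G$ is $\gamma_1 G := G$,
$\gamma_{q+1} G := [G, \gamma_q G]$, where $[g,h] := ghg^{-1}h^{-1}$. An
\emph{ordered group} carries a total order invariant under left and right
multiplication. For a ring $R$ and an alphabet $\XX$, $\Ser{R}$ is the
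ring of series in noncommuting letters which commute with $R$. The
coefficient of a word $u$ in a series $f$ is $\langle u, f \rangle$. The
\emph{order} $\ord f$ is the least length of a word with nonzero
coefficient, and $\ord 0 := \infty$. The homogeneous component of degree
$\ord f$ is the \emph{initial form} of $f$. Morphisms are applied to
matrices entrywise.

\section{Equations in the completion of a free group}
\label{sec:equations}
We describe here the group in which equations are solved, and then the
solutions and their derivatives.

\subsection{Ordered groups and series}

\subsubsection{Group-like series}
Let $X$ be a finite set, $F$ be the free group on $X$, and
$\XX := \{\xx : x \in X\}$ be an alphabet in bijection with $X$. We set
$A := \Ser{\Q}$. Let $\Delta : A \to A \mathbin{\hat\otimes} A$ be the
continuous algebra morphism with
$\Delta \xx = \xx \otimes 1 + 1 \otimes \xx$. The series $g$ with constant
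term $1$ such that $\Delta g = g \otimes g$ form a group $\G$. They are
the exponentials of the Lie series~\cite[Chapter~3]{Reu93}. When $X$ is
empty, $\G$ is trivial and there is nothing to decide about it, so we
assume that $X$ is nonempty.

The \emph{depth} of $g \in \G$ is $\dep(g) := \ord(g-1)$. If $g \ne 1$,
the initial form of $g-1$ is a Lie polynomial. For $c \geq 1$, let
$\G^{(c)}$ be the quotient of $\G$ by the subgroup of the elements of
depth greater than $c$, and let $\G^{(\infty)} := \G$. Through
$x \mapsto \exp \xx$, the group $\G^{(c)}$ is the rationalization of
$F / \gamma_{c+1} F$, and $\G = \varprojlim \G^{(c)}$ is the Malcev
completion of $F$~\cite[Appendix~A]{Qui69}.

\subsubsection{Leading words} \label{sss:leading}
Order the words on $\XX$ by length, and lexicographically for equal
lengths. The \emph{leading word} of $g \in \G \setminus \{1\}$ is the
least word in the support of $g-1$, and $g$ is \emph{positive} if the
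coefficient of this word is positive. For a nonempty word $u$, let $\G_u$
consist of $1$ and of the elements whose leading word is at least $u$.

Computing modulo the words longer than $u$, one sees that $\G_u$ is a
normal subgroup and that $g \mapsto \langle u, g \rangle$ is a morphism
$\G_u \to \Q$ invariant under conjugation by $\G$. Hence a nonempty
product of conjugates of positive elements is positive, and its leading
word is the least of their leading words. Thus $\G$ is an ordered group in
which every $\G_u$ is convex. The quotients $\G/\G_u$, among which are the
$\G^{(c)}$ for finite $c$, are ordered accordingly.

\subsubsection{Malcev--Neumann series}
For a ring $R$ and an ordered group $H$, let $\MN{R}{H}$ be the ring of
series on $H$ with coefficients in $R$ and well-ordered support. We use
the following results of~\cite{Neu49}. If $R$ is a domain, the leading
term of a product is the product of the leading terms. If $R$ is a skew
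field, so is $\MN{R}{H}$. If $S$ is a finite set of elements greater than
$1$, the monoid generated by $S$ is well-ordered and each of its elements
has finitely many factorizations over $S$. This last statement is
\emph{Neumann's lemma}.

Let $\FF$ be the free group on $\XX$. We order it first by the total
exponent sum, and then by any order making it an ordered group. The words
on $\XX$ form a well-ordered subset, so that $\Ser{R}$ is a subring of
$\MN{R}{\FF}$. The order of a series is the exponent sum of its leading
monomial.

\begin{Lemma} \label{lem:recurrence}
Let $\K$ be a skew field. Let $\lambda$, $U$, and $p$ be a row, a square
matrix, and a column of size $d$ over $\Ser{\K}$. Then, for all
$n \geq 0$,
\begin{equation}
    \ord(\lambda U^n p) \geq \min_{0 \leq i < d} \ord(\lambda U^i p).
\end{equation}
\end{Lemma}
\begin{proof}
The order extends to a discrete valuation of the skew field
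$\MN{\K}{\FF}$. Its valuation ring $V$ is a local principal left ideal
domain containing $\Ser{\K}$. Let $\mathfrak{n}$ be its maximal ideal. The
left submodule $\Lambda$ of $V^d$ spanned by the rows $\lambda U^n$ is
free of rank at most $d$. The vector space
$\Lambda / \mathfrak{n}\Lambda$ has dimension at most $d$ and is spanned
by the iterates of one vector under a linear map, hence by the first $d$
iterates. By Nakayama's lemma, every $\lambda U^n$ is a left $V$-linear
combination of the $\lambda U^i$, $i < d$. It remains to multiply by $p$.
\end{proof}

\subsection{Nonsingular systems}

\subsubsection{Weighted bud generating systems}
Following~\cite{Gir19}, a \emph{bud generating system} consists of a
nonsymmetric ground operad, a finite set $\Col$ of colors, sets
$I, T \subseteq \Col$ of initial and terminal colors, and finitely many
rules. A rule is a triple $(a, o, v)$, where $o$ is an element of the
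operad, $a$ is its output color, and $v$ is the word of its input colors.
A \emph{syntax tree} is obtained by grafting rules so that the colors
match. We allow repeated rules and give each rule a rational
\emph{weight}. The weight of a tree is the product of the weights of its
rules. The \emph{syntactic series} is the weighted sum of the evaluations
of the trees with output color in $I$ and input colors in $T$.

Two ground operads are needed. The first is the associative operad, for
which a rule amounts to a production $a \to v$ and a tree evaluates to its
word of input colors. The second is a group, and appears in
Section~\ref{sec:positive}.

\subsubsection{The solution}
Let $Y$ be a set of $m$ unknowns, $Z := X \sqcup Y$, and $\Gamma$ be the
free group on $Z$. The Fox derivatives~\cite{Fox53} of $g \in \Gamma$ are
the elements $\partial_z g$ of $\Q[\Gamma]$ determined by
\begin{equation} \label{equ:fox}
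    g - 1 = \sum_{z \in Z} (\partial_z g)(z - 1).
\end{equation}
If $\varepsilon$ is the augmentation, $\varepsilon(\partial_z g)$ is the
exponent sum of $z$ in $g$. A \emph{system} is a family $(r_y)_{y \in Y}$
of elements of $\Gamma$, and its \emph{Jacobian matrix} is
$M := (\partial_{y'} r_y)_{y, y' \in Y}$. The system is \emph{nonsingular}
if $\varepsilon(M)$ is invertible over $\Q$. From now on, a nonsingular
system is fixed. All the algorithms below take it as a part of their
input.

\begin{Proposition} \label{prop:solution}
There is a unique morphism $\theta : \Gamma \to \G$ such that
$\theta(x) = \exp \xx$ for $x \in X$ and $\theta(r_y) = 1$ for $y \in Y$.
The coefficients $\langle u, \theta(g) \rangle$ are computable.
\end{Proposition}
\begin{proof}
Let $A'$ be $A$ or $A \mathbin{\hat\otimes} A$, and let
$\Col := Z \sqcup Z^{-1}$. A morphism from $\Gamma$ to the group of the
elements of $A'$ with constant term $1$ has the form
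$a \mapsto 1 + \eta_a$, $a \in \Col$, where the $\eta_a$ have no constant
term and satisfy
\begin{equation} \label{equ:inverse_rules}
    \eta_{z^{-1}} = - \eta_z - \eta_z \eta_{z^{-1}}, \qquad z \in Z.
\end{equation}
The image of $r_y - 1$ is a polynomial in the $\eta_a$. After
substituting~\eqref{equ:inverse_rules} in its terms of degree $1$, its
linear part becomes $\sum_z \varepsilon(\partial_z r_y) \eta_z$.
Multiplying by $\varepsilon(M)^{-1}$, we find that the morphism kills all
the $r_y$ if and only if
\begin{equation} \label{equ:unknown_rules}
    \eta_y = \sum_{x \in X} \alpha_{y,x} \eta_x + P_y(\eta),
    \qquad y \in Y,
\end{equation}
for some computable rationals $\alpha_{y,x}$ and polynomials $P_y$ whose
monomials have degree at least~$2$.

Read each monomial on the right of~\eqref{equ:inverse_rules}
and~\eqref{equ:unknown_rules} as a weighted rule over the associative
operad, with $X$ as set of terminal colors. Unary rules lead from $Z^{-1}$
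to $Z$ or from $Y$ to $X$, so there are finitely many syntax trees of each
arity. Once the $\eta_x$, $x \in X$, are prescribed, the syntactic series
with initial color $a$, evaluated at the $\eta_x$, gives a solution
$\eta_a$. The solution is unique, since the equations determine its
homogeneous components one after the other.

Taking $A' = A$ and $\eta_x = \exp \xx - 1$, we obtain a morphism $\theta$
with computable coefficients. The morphisms $g \mapsto \Delta \theta(g)$
and $g \mapsto \theta(g) \otimes \theta(g)$ agree on $X$ and kill the
$r_y$. By uniqueness they are equal, so $\theta$ takes its values in $\G$.
\end{proof}

We call $\theta$ the \emph{solution}%
\footnote{See Sections~\ref{sss:ex_hidden} and~\ref{sss:ex_depth}.}
and extend it linearly to $\Q[\Gamma] \to A$. For $g \in \Gamma$, we write
$[g]_c$ for the class of $\theta(g)$ in $\G^{(c)}$. The depth, the leading
word, and the positivity of $g$ are by definition those of $\theta(g)$.
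For finite $c$, the equality $[g]_c = [h]_c$ is decidable.

\subsubsection{Derivatives}
The substitution $\xx \mapsto \exp \xx - 1$ is an automorphism of $A$
preserving initial forms. Hence, for $g \in \Gamma$, there are unique
series $\phi_{g,x} \in A$ such that
\begin{equation} \label{equ:derivative}
    \theta(g) - 1 = \sum_{x \in X} \phi_{g,x} \, (\exp \xx - 1).
\end{equation}
If $g$ has finite depth $N$ and $\theta(g) - 1$ has initial form
$\sum_x f_x \xx$, then $\ord \phi_{g,x} \geq N - 1$ and the component of
degree $N-1$ of $\phi_{g,x}$ is $f_x$. Let $\lambda_g$ be the row
$(\partial_y g)_{y \in Y}$ and $p_x$ be the column
$(\partial_x r_y)_{y \in Y}$.

\begin{Lemma} \label{lem:rational}
The matrix $\theta(M)$ is invertible over $A$, and
\begin{equation}
    \phi_{g,x} = \theta(\partial_x g)
    - \theta(\lambda_g) \, \theta(M)^{-1} \theta(p_x).
\end{equation}
\end{Lemma}
\begin{proof}
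The constant term of $\theta(M)$ is $\varepsilon(M)$. By~\eqref{equ:fox}
and the uniqueness in~\eqref{equ:derivative},
$\phi_{g,x} = \theta(\partial_x g)
+ \sum_y \theta(\partial_y g) \phi_{y,x}$. The left side is zero when $g$
is one of the $r_y$, so the column $(\phi_{y,x})_{y}$ is
$-\theta(M)^{-1} \theta(p_x)$.
\end{proof}

\section{Twisted orders} \label{sec:orders}
This section introduces the orders $\nu_c$ and proves the two estimates
which force them to vary when a relation fails.

\subsection{Twisted series}

\subsubsection{Twisting by a quotient group}
For $1 \leq c \leq \infty$, let $\M_c$ be the skew field
$\MN{\Q}{\G^{(c)}}$. We define an algebra morphism
\begin{equation}
    \theta_c : \Q[\Gamma] \to \Ser{\M_c}, \qquad
    \theta_c(g) := [g]_c \, \theta(g) \quad (g \in \Gamma).
\end{equation}
The constant term of $\theta_c(e)$ is the image of $e$ in $\Q[\G^{(c)}]$,
denoted by $[e]_c$. The \emph{$c$-blocks} of $e = \sum_g \alpha_g g$ are
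the classes of its support for the relation $[g]_c = [h]_c$. Distinct
group elements being linearly independent in $\M_c$,
\begin{equation} \label{equ:blocks}
    \ord \theta_c(e) = \min_C \, \ord \sum_{g \in C} \alpha_g \theta(g),
\end{equation}
where $C$ runs over the $c$-blocks of $e$.

\subsubsection{Twisting by the coproduct}
Let $c$ be finite. Let $A_c$ be the completion, with respect to the
degree, of the enveloping algebra of the free nilpotent Lie algebra of
class $c$ on $\XX$. This enveloping algebra is a Noetherian domain, and so
is its completion $A_c$. The projection $\pi_c : A \to A_c$ is injective
in degrees at most $c$ and identifies $\G^{(c)}$ with a group of
group-like elements of $A_c$. These are distinct characters of the graded
dual of the enveloping algebra, so they are linearly independent. Thus
$\Q[\G^{(c)}] \subseteq A_c$. We set
\begin{equation}
    \Delta_c := (\pi_c \otimes \mathrm{id}) \circ \Delta :
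    A \to A_c \mathbin{\hat\otimes} A = \Ser{A_c},
    \qquad \nu_c(f) := \ord \Delta_c(f).
\end{equation}
The \emph{twisted order} $\nu_c$ counts only the degree in the second
tensor factor.

\begin{Lemma} \label{lem:comparison}
For finite $c$, the matrix $[M]_c$ is invertible over $\M_c$, the matrix
$\theta_c(M)$ is invertible over $\Ser{\M_c}$, and in this last ring
\begin{equation} \label{equ:comparison}
    \nu_c(\phi_{g,x}) = \ord \bigl( \theta_c(\partial_x g)
    - \theta_c(\lambda_g) \, \theta_c(M)^{-1} \theta_c(p_x) \bigr).
\end{equation}
\end{Lemma}
\begin{proof}
The image $H$ of $\Gamma$ in $\G^{(c)}$ is finitely generated and
nilpotent. The domain $\Q[H]$ is therefore Noetherian and has an Ore skew
field of fractions $\K$ (see~\cite[Chapters~1 and~2]{MR01}). The skew
field $\K$ embeds both in $\M_c$ and in the Ore skew field of $A_c$.

The morphism $\theta_c$ takes its values in $\Ser{\Q[H]}$. Viewed in
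$\Ser{A_c}$, it equals $\Delta_c \circ \theta$, because each $\theta(g)$
is group-like. The matrix $[M]_c = \pi_c \theta(M)$ is invertible over
$A_c$, so it has no kernel over $\K$ and is invertible over $\K$. Hence
the expression in~\eqref{equ:comparison} is defined in $\Ser{\K}$. Its
order is unchanged by either embedding of $\K$, and the second one sends
it to $\Delta_c(\phi_{g,x})$ by Lemma~\ref{lem:rational}.
\end{proof}

\subsection{Two estimates}

\subsubsection{Upper bound}

\begin{Proposition} \label{prop:upper}
If $g \in \Gamma$ has finite depth $N > c$, then there is $x \in X$ such
that $\nu_c(\phi_{g,x}) \leq N - 1 - c$.
\end{Proposition}
\begin{proof}
Let $\mathsf{t}$ be a new letter, and let $\delta_x$ be the linear map
sending a word to the sum of the words obtained by replacing one
occurrence of $\xx$ by $\mathsf{t}$. Let $\mathrm{ad}$ be the action of
$\Q\langle \XX \rangle$ on $\Q\langle \XX, \mathsf{t} \rangle$ in which a
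letter acts by bracketing on the left. Any Lie polynomial
$f = \sum_x f_x \xx$ satisfies
\begin{equation} \label{equ:adjoint}
    \delta_x f = \mathrm{ad}(f_x)(\mathsf{t})
    = \sum f_x' \, \mathsf{t} \, S(f_x''),
\end{equation}
where $\Delta f_x = \sum f_x' \otimes f_x''$ and $S$ is the antipode.
Indeed, the first equality holds for letters, and it passes to brackets
since $[f,h]_x = f h_x - h f_x$ and
$\delta_x [f,h] = [f, \delta_x h] - [h, \delta_x f]$. The second one is
the usual formula for the adjoint action.

Let $f$ be the initial form of $\theta(g) - 1$. Choose a word in its
support, and let $\xx$ be its letter in position $c+1$. Then $\delta_x f$
contains a word with $\mathsf{t}$ in position $c+1$.
By~\eqref{equ:adjoint}, the component of bidegree $(c, N-1-c)$ of
$\Delta f_x$ is nonzero. This is also the component of that bidegree of
$\Delta \phi_{g,x}$, and $\pi_c$ is injective in degree $c$.
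\end{proof}

\subsubsection{Lower bound}

\begin{Proposition} \label{prop:lower}
From $g \in \Gamma$, $x \in X$, and a finite $c$, one can compute an
integer $L_c(g,x)$ such that
\begin{equation}
    \ord \phi_{g,x} \leq \nu_c(\phi_{g,x}) + L_c(g,x).
\end{equation}
\end{Proposition}
\begin{proof}
Let $\Sigma \subseteq \G^{(c)}$ consist of $1$ and of the classes of the
elements in the supports of $\partial_x g$ and of the entries of
$\lambda_g$, $M$, and $p_x$. Finitely generated nilpotent groups have
polynomial growth~\cite{Wol68}, so we can find a power $\Omega$ of
$\Sigma$ with
\begin{equation} \label{equ:folner}
    m \, \#(\Omega \Sigma) < (m+1) \, \# \Omega.
\end{equation}
The finite set $\Omega\Sigma$ is linearly independent in $A_c$. We can
thus find an integer $L$ such that it remains independent modulo the terms
of degree greater than $L$. We set $L_c(g,x) := L$.

Let $\Phi := \Delta_c(\phi_{g,x})$, which we may assume to be nonzero. We
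work in the domain $\MN{A_c}{\FF}$. It contains $\Ser{A_c}$ and the skew
field $D := \MN{\Q}{\FF}$, which commutes with $A_c$. The left $D$-span
$D\Omega$ has dimension $\#\Omega$, and the coefficients of its elements
lie in the $\Q$-span of $\Omega$. The same holds for $\Omega\Sigma$.
By~\eqref{equ:folner}, the left $D$-linear map
\begin{equation}
    D\Omega \times (D\Omega)^m \to (D\Omega\Sigma)^m, \qquad
    (q, q') \mapsto q \, \theta_c(\lambda_g) - q' \theta_c(M)
\end{equation}
has a nonzero element $(q,q')$ in its kernel. Since $\theta_c(M)$ is
invertible over $\Ser{A_c}$, we have $q \ne 0$. By
Lemma~\ref{lem:rational},
\begin{equation}
    q \Phi = q \, \theta_c(\partial_x g) - q' \theta_c(p_x)
    \in D\Omega\Sigma.
\end{equation}
The leading coefficient of $q\Phi$ is a nonzero rational combination of
elements of $\Omega\Sigma$, so it has a nonzero component of degree at
most $L$. It is a multiple of the leading coefficient of $\Phi$, which
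therefore has the same property. The leading monomial of $\Phi$ is a word
of length $\nu_c(\phi_{g,x})$. Hence $\Phi$ has a nonzero component of
total degree at most $\nu_c(\phi_{g,x}) + L$. As $\Delta_c$ preserves the
total degree, so has $\phi_{g,x}$.
\end{proof}

\section{Positive bud generating systems} \label{sec:positive}
We now take $\Gamma$ as ground operad. We show that, under a positivity
condition, the twisted orders of a syntactic series can be read on
finitely many polynomials, and that such series are enough to invert the
Jacobian matrix.

\subsection{Positive systems and their series}

\subsubsection{Definitions}
In a bud generating system $\B$ over $\Gamma$, a rule $(a,g,b)$ is an
arrow from the color $a$ to the color $b$, labeled by $g \in \Gamma$. A
syntax tree is a \emph{path} $\pi$, possibly empty. Its evaluation is the
product $g_\pi$ of the labels of its rules, called its \emph{label}. A
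\emph{derivation} is a path from an initial color to a terminal one. A
\emph{cycle} is a nonempty closed path.

We say that $\B$ is a \emph{positive system} if the label of each of its
cycles is positive%
\footnote{See Section~\ref{sss:ex_positive}.}.
The label of a cycle is a product of conjugates of labels of simple
cycles. By Section~\ref{sss:leading}, it is enough to check positivity on
simple cycles, so positive systems can be effectively enumerated. For the
same reason, the set $W(\B)$ of the leading words of the labels of the
cycles of a positive system is finite and computable. The \emph{level}
$\lev(\B)$ is the greatest length of a word of $W(\B)$, or $1$ if there is
no cycle.

\begin{Lemma} \label{lem:summable}
Let $\B$ be a positive system and $\lev(\B) \leq c \leq \infty$. The
elements $[g_\pi]_c$, where $\pi$ runs over the paths of $\B$, form a
well-ordered set, and each of them comes from finitely many paths.
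\end{Lemma}
\begin{proof}
Every cycle $\pi$ satisfies $[g_\pi]_c > 1$, so removing a cycle from a
path decreases the class of its label. For each color $a$, there is thus a
least class $h_a$ among those of the paths ending at $a$. Give to the rule
$(a,g,b)$ the modified label $h_a [g]_c h_b^{-1}$, which is at least $1$.
Any $\#\Col$ consecutive rules of a path contain a cycle, and hence a rule
whose modified label is greater than $1$. Neumann's lemma gives the
statement for the modified labels. Along the paths from $a$ to $b$, they
differ from the original ones by the fixed factors $h_a$ and $h_b^{-1}$.
\end{proof}

\subsubsection{Twisted syntactic series}
By Lemma~\ref{lem:summable}, the series $\wt(\pi) \theta_c(g_\pi)$ can be
summed over any set of paths, separately on each word on $\XX$. These sums
can be regrouped and multiplied term by term. For
$\lev(\B) \leq c \leq \infty$, we set
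\begin{equation}
    \synt_c(\B) := \sum_{\pi \text{ derivation}}
    \wt(\pi) \, \theta_c(g_\pi) \in \Ser{\M_c},
\end{equation}
and we denote by $s_c(\B) \in \M_c$ the constant term of this series.

An element $e$ of $\Q[\Gamma]$ is seen as a system with two colors and
parallel rules, so that $\synt_c(e) = \theta_c(e)$. The \emph{sum} of two
systems is their disjoint union. Their \emph{product} is obtained by
joining each terminal color of the first to each initial color of the
second by a rule of label $1$ and weight $1$; it keeps the initial colors
of the first and the terminal colors of the second. These operations
create no cycle, and $\synt_c$ sends them to the sum and the product of
series.

\subsubsection{Restrictions}
Let $P$ be a set of derivations of $\B$. A \emph{restriction} of $\B$ to
$P$ is a system $\B'$ with a morphism of directed graphs $\B' \to \B$
which preserves labels and weights and induces a bijection from the
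derivations of $\B'$ to $P$. If $\B$ is positive, then so is $\B'$, and
$W(\B') \subseteq W(\B)$. Every finite set of derivations has a
restriction. Restrictions can be composed, and restrictions to disjoint
sets can be added.

\subsection{Slices}
The next lemma records information about a path in its last color. It is
the common step of the two inductions that follow.

\begin{Lemma} \label{lem:slices}
Let $\B$ be a positive system having a cycle, and let $u := \min W(\B)$.
One can compute a finite set $\Xi \subseteq \G/\G_u$ and integers $K$ and
$d$ such that the derivations of $\B$ are partitioned into possibly empty
sets $P_{\xi,n}$, $\xi \in \Xi$, $n \geq -K$, with the following
properties.
\begin{enumerate}
\item One can compute a restriction $\B_{\xi,n}$ of $\B$ to $P_{\xi,n}$
such that $u \notin W(\B_{\xi,n})$.
\item The sets $\bigcup_n P_{\xi,n}$ and $\bigcup_{n \geq 1} P_{\xi,n}$
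have restrictions.
\item Let $\pi \in P_{\xi,n}$ with $(\xi,n) \ne (1,0)$. Then $g_\pi$ is
positive if and only if $\xi > 1$, or $\xi = 1$ and $n \geq 1$.
\item For $\lev(\B) \leq c \leq \infty$, derivations lying in different
sets have labels with different classes in $\G^{(c)}$.
\item For $\lev(\B) \leq c \leq \infty$ and $\xi \in \Xi$, there are
$\lambda$, $U$, and $p$ of size $d$ over $\Ser{\M_c}$ such that
$\synt_c(\B_{\xi,n}) = \lambda U^n p$ for all $n \geq 0$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Removing a cycle from a path does not change the class of its label in
$\G/\G_u$. Hence the labels of the paths starting at initial colors have
finitely many classes, which form the set $\Xi$. Replace the colors by the
pairs $(a,\xi)$ such that one of these paths ends at $a$ and has class
$\xi$, and lift the rules accordingly. The initial colors are the $(a,1)$,
$a \in I$, and the terminal colors are the $(a,\xi)$, $a \in T$. This is a
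restriction of $\B$ to all its derivations, and we work with it. Each
color $a$ is now reached from an initial color, and all the paths reaching
it in this way have the same class $\xi(a)$.

Choose $t_\xi \in \Gamma$ of class $\xi$ for each $\xi \in \Xi$, with
$t_1 = 1$. For a path $\pi$ from $a$ to $b$, the element
$\theta(t_{\xi(a)} g_\pi t_{\xi(b)}^{-1})$ lies in $\G_u$. The
\emph{charge} of $\pi$ is
\begin{equation} \label{equ:charge}
    \chi(\pi) := \kappa \, \bigl\langle u,
    \theta\bigl(t_{\xi(a)} \, g_\pi \, t_{\xi(b)}^{-1}\bigr) \bigr\rangle,
\end{equation}
where $\kappa$ is a positive integer making the charges of all the rules
integers. The charge is additive along paths. The charge of a cycle is
nonnegative, and it is zero exactly when the leading word of its label is
not $u$. Let $K_0$ be the sum of the absolute values of the charges of the
rules, and $K := 3K_0 + 1$. By removing cycles, we see that every path has
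charge at least $-K_0$.

Let $P_{\xi,n}$ be the set of the derivations of class $\xi$ and charge
$n$. Point~(\textit{iii}) follows from~\eqref{equ:charge} and the
convexity of $\G_u$. Point~(\textit{iv}) holds because $u$ has length at
most $c$, so that $[g_\pi]_c$ determines the class and the charge of a
derivation~$\pi$.

For~(\textit{i}), every prefix of a derivation of charge $n$ has its
charge between $-K$ and $n+K$. Take as colors the pairs $(a,j)$ with
$-K \leq j \leq n+K$, and let each rule add its charge to $j$. The initial
colors are the $(a,0)$ with $a$ initial, and the terminal colors are the
$(a,n)$ with $a$ terminal and $\xi(a) = \xi$. This is a restriction to
$P_{\xi,n}$ whose cycles have charge zero.

For~(\textit{ii}), the first set is obtained by keeping the terminal
colors of class $\xi$. For the second, use in addition a counter
$j \in \{-K, \dots, K\} \cup \{\infty\}$ which records the charge, and
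which becomes and stays $\infty$ as soon as the charge exceeds $K$. When
this happens, the final charge is at least $1$. We accept the values
$j \geq 1$, including $\infty$.

For~(\textit{v}), let $\mu(a)$ be the least charge of a path from an
initial color to $a$, so that $|\mu(a)| \leq K_0$. The \emph{excess} of
such a path $\pi$ is $\chi(\pi) - \mu(a) \geq 0$. Appending a rule $\rho$
from $a$ to $b$ increases the excess by the \emph{increment}
$\mu(a) + \chi(\rho) - \mu(b)$, which lies between $0$ and $K$. We sum the
terms $\wt(\pi) \theta_c(g_\pi)$ over three kinds of paths, sorted by
their endpoints. Let $V_n$ be the row given by the paths of excess $n$
starting at initial colors, $J_i$ be the matrix given by the rules of
increment $i$, and $J_0^*$ be the matrix given by the paths whose rules
all have increment $0$. An empty path has excess at most $K$, so a path of
excess $n > K$ contains a rule of positive increment. Cutting it at the
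last such rule gives
\begin{equation} \label{equ:slice_recurrence}
    V_n = \sum_{1 \leq i \leq K} V_{n-i} \, J_i \, J_0^*, \qquad n > K.
\end{equation}
Let $\Lambda_n := (V_{n-K}, \dots, V_{n+K})$, and let $d$ be the size of
this row. By~\eqref{equ:slice_recurrence}, there is a matrix $U$ such that
$\Lambda_{n+1} = \Lambda_n U$ for all $n \geq 0$. Finally,
$\synt_c(\B_{\xi,n})$ is the sum of the entries $V_{n - \mu(a)}(a)$ over
the terminal colors $a$ of class $\xi$. It is thus equal to
$\Lambda_n p = \Lambda_0 U^n p$ for a column $p$ independent of $n$.
\end{proof}

\subsection{Test sets and inverses}

\subsubsection{Test sets}

\begin{Theorem} \label{thm:test}
From a positive system $\B$, one can compute a finite set
$\Test(\B) \subseteq \Q[\Gamma]$ such that, for all $c$ with
$\lev(\B) \leq c \leq \infty$,
\begin{equation}
    \ord \synt_c(\B) = \min_{e \in \Test(\B)} \ord \theta_c(e).
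\end{equation}
\end{Theorem}
\begin{proof}
We argue by induction on $\# W(\B)$. If there is no cycle, there are
finitely many derivations, and we take the single element
$\sum_\pi \wt(\pi) g_\pi$. Otherwise, we apply Lemma~\ref{lem:slices}. By
Point~(\textit{iv}), no cancellation occurs between different slices, so
$\ord \synt_c(\B)$ is the minimum of the $\ord \synt_c(\B_{\xi,n})$. By
Point~(\textit{v}) and Lemma~\ref{lem:recurrence}, the indices
$-K \leq n < d$ are enough to reach this minimum. By Point~(\textit{i}),
the induction hypothesis applies to the corresponding systems, whose
levels are at most $\lev(\B)$. We take the union of their test sets.
\end{proof}

The set $\Test(\B)$ does not depend on $c$. Looking at constant terms, we
get
\begin{equation} \label{equ:zero_test}
    s_c(\B) = 0 \quad \text{if and only if} \quad
    [e]_c = 0 \text{ for all } e \in \Test(\B).
\end{equation}
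The $c$-blocks of an element of $\Q[\Gamma]$ are its $\infty$-blocks when
$c$ is large. Therefore, for all large enough $c$, the series $s_c(\B)$ is
zero if and only if $s_\infty(\B)$ is zero.

\subsubsection{Inverses}

\begin{Lemma} \label{lem:truncation}
Any positive system $\B$ has a restriction to the set of its derivations
with positive labels.
\end{Lemma}
\begin{proof}
We argue by induction on $\# W(\B)$. If there is no cycle, the set is
finite. Otherwise, by Lemma~\ref{lem:slices}(\textit{iii}), it is the
disjoint union of the sets $\bigcup_n P_{\xi,n}$ for $\xi > 1$, of
$\bigcup_{n \geq 1} P_{1,n}$, and of the set of the derivations of
$P_{1,0}$ with positive labels. The first two kinds have restrictions by
Point~(\textit{ii}), and the last set has one by the induction hypothesis
for $\B_{1,0}$.
\end{proof}

\begin{Lemma} \label{lem:field}
The series $s_\infty(\B)$ of the positive systems form a skew subfield
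$\mathbb{D}$ of $\M_\infty$.
\end{Lemma}
\begin{proof}
They form a subring containing the image of $\Q[\Gamma]$. Let
$s = s_\infty(\B)$ be nonzero. Its leading term is $\alpha [g]_\infty$ for
some $g \in \Gamma$ and $\alpha \in \Q \setminus \{0\}$. After multiplying
by $\alpha^{-1} g^{-1}$, we may assume that this term is $1$. Then
$s = 1 + s'$ with $s' = s_\infty(\B')$, where $\B'$ is given by
Lemma~\ref{lem:truncation}.

Add to $\B'$ a color $*$, a rule $(*,1,a)$ of weight $-1$ for each initial
color $a$, and a rule $(a,1,*)$ of weight $1$ for each terminal color $a$.
Make $*$ the only initial and the only terminal color. Every derivation of
$\B'$ has a positive label, so the new system is positive. Its derivations
are the finite sequences of derivations of $\B'$, so its series $t$
satisfies $t = 1 - s't$. Thus $t = s^{-1}$.
\end{proof}

\begin{Proposition} \label{prop:inverse}
There is an $m \times m$ matrix $\mathbf{B}$ of positive systems such that
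$[M]_\infty \, s_\infty(\mathbf{B})$ is the identity matrix.
\end{Proposition}
\begin{proof}
Otherwise, $[M]_\infty$ is not invertible over $\mathbb{D}$, and there is
a column $\mathbf{v}$ of positive systems with
$s_\infty(\mathbf{v}) \ne 0$ and $s_\infty(M \mathbf{v}) = 0$. By the
remark following~\eqref{equ:zero_test}, for a large finite $c$ we have
$s_c(\mathbf{v}) \ne 0$ and $[M]_c \, s_c(\mathbf{v}) = 0$. This
contradicts Lemma~\ref{lem:comparison}.
\end{proof}

\section{Decision procedures} \label{sec:decision}
We first decide the relations of the solution of a nonsingular system, and
then turn to groups and links.

\subsection{Relations of the solution}

\subsubsection{Certificates}
For a finite set $E \subseteq \Q[\Gamma]$, let $\Rel_c(E)$ be the finite
set of the elements $g^{-1}h$, where $g$ and $h$ lie in one $c$-block of
an element of $E$. For large $c$, it is equal to $\Rel_\infty(E)$, which
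is contained in the kernel of $\theta$.

Let $w \in \Gamma$. A \emph{candidate} is a pair $(\mathbf{B}, c)$, where
$\mathbf{B}$ is an $m \times m$ matrix of positive systems and $c$ is a
positive integer at least as large as their levels. The entries
$\mathcal{E}_{ij}$ of $M\mathbf{B} - \mathrm{Id}$ and the systems
\begin{equation}
    \mathcal{D}_{g,x} := \partial_x g - \lambda_g \mathbf{B} p_x,
    \qquad g \in \Gamma, \ x \in X,
\end{equation}
are positive, of levels at most $c$. We compute successively
\begin{equation}
\begin{aligned}
    E &:= \bigcup_{i,j} \Test(\mathcal{E}_{ij}), &
    R &:= \{w\} \cup \Rel_c(E), \\
    E' &:= \bigcup_{g \in R, \, x \in X} \Test(\mathcal{D}_{g,x}),
    \qquad &
    c' &:= c + \max_{g \in R, \, x \in X} L_c(g,x).
\end{aligned}
\end{equation}
The candidate is a \emph{certificate} for $w$ if
\begin{enumerate}[label=(C\arabic*)]
\item $[e]_c = 0$ for all $e \in E$;
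\item every element of $R \cup \Rel_c(E')$ has depth greater than $c'$.
\end{enumerate}
Both conditions are decidable, by Proposition~\ref{prop:solution}.

\begin{Proposition} \label{prop:complete}
If $\theta(w) = 1$, then $w$ has a certificate.
\end{Proposition}
\begin{proof}
Take $\mathbf{B}$ as in Proposition~\ref{prop:inverse}. Then
$s_\infty(\mathcal{E}_{ij}) = 0$, so by~\eqref{equ:zero_test}
Condition~(C1) holds for every $c$. For large $c$, we have
$\Rel_c(E) = \Rel_\infty(E)$, and then $R$ and $E'$ no longer depend on
$c$. For still larger $c$, we have $\Rel_c(E') = \Rel_\infty(E')$. All the
elements appearing in~(C2) then have infinite depth.
\end{proof}

\begin{Proposition} \label{prop:sound}
If $w$ has a certificate, then $\theta(w) = 1$.
\end{Proposition}
\begin{proof}
Let $N$ be the least depth of an element of $R$. Since $w \in R$, it is
enough to show that $N$ is infinite. Assume that it is finite. By~(C2),
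$N > c'$. Let $b$ be either $c$ or $c'$.

Consider a $c$-block of an element $e$ of $E$. By~(C1), its coefficients
sum to zero. If $g$ and $h$ lie in this block, then $g^{-1}h$ lies in $R$
and has depth at least $N > b$. Thus $[g]_b = [h]_b$ and
$\ord(\theta(g) - \theta(h)) \geq N$. It follows that
$\ord \theta_b(e) \geq N$. By Theorem~\ref{thm:test}, the entries of
$\theta_b(M) \synt_b(\mathbf{B}) - \mathrm{Id}$ have order at least $N$,
and hence so have those of $\synt_b(\mathbf{B}) - \theta_b(M)^{-1}$. By
Lemma~\ref{lem:comparison} and Theorem~\ref{thm:test}, for all $g \in R$
and $x \in X$,
\begin{equation}
    \min\bigl(N, \nu_b(\phi_{g,x})\bigr)
    = \min\bigl(N, \ord \synt_b(\mathcal{D}_{g,x})\bigr)
    = \min\Bigl(N, \min_{e \in \Test(\mathcal{D}_{g,x})}
    \ord \theta_b(e)\Bigr).
\end{equation}
By~(C2), each element of $E'$ has the same $c$-blocks and $c'$-blocks.
By~\eqref{equ:blocks}, the right side is the same for both values of $b$,
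so that
\begin{equation} \label{equ:constant}
    \min\bigl(N, \nu_c(\phi_{g,x})\bigr)
    = \min\bigl(N, \nu_{c'}(\phi_{g,x})\bigr).
\end{equation}

Now choose $g \in R$ of depth $N$. Proposition~\ref{prop:upper} gives
$x \in X$ with $\nu_{c'}(\phi_{g,x}) \leq N - 1 - c'$.
By~\eqref{equ:constant}, $\nu_c(\phi_{g,x})$ satisfies the same bound.
Proposition~\ref{prop:lower} then yields
\begin{equation}
    N - 1 \leq \ord \phi_{g,x} \leq N - 1 - c' + L_c(g,x) \leq N - 1 - c,
\end{equation}
which is impossible since $c \geq 1$.
\end{proof}

\subsubsection{The algorithm}

\begin{Theorem} \label{thm:main}
There is an algorithm which, given a nonsingular system with solution
$\theta$ and a word $w \in \Gamma$, decides whether $\theta(w) = 1$ and
otherwise returns the depth of $\theta(w)$.
\end{Theorem}
\begin{proof}
Run two searches in parallel. The first computes the homogeneous
components of $\theta(w) - 1$ and stops at the first nonzero one. The
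second enumerates the candidates and stops at the first certificate. By
Propositions~\ref{prop:complete} and~\ref{prop:sound}, the second search
stops if and only if the first does not.
\end{proof}

\subsection{Groups and links}

\subsubsection{Free completions}
Let $G$ be a group given by a finite generating set $Z$ and a set of
relators. Let $m$ be the rank of the matrix of the exponent sums of the
relators. A nonsingular $m \times m$ submatrix selects $m$ relators and a
set $Y$ of $m$ generators, and hence a nonsingular system with
$X := Z \setminus Y$. Let $\theta$ be its solution.

The set $X$ gives a basis of $H_1(G) \otimes \Q$. Therefore, if $Q_c$ is
the rationalization of $G/\gamma_{c+1}G$, the morphism $F \to G$ induces
surjections $\iota_c : \G^{(c)} \to Q_c$. The Malcev completion
$\varprojlim Q_c$ is free if and only if all the $\iota_c$ are bijective.
By comparing dimensions, this means that $G/\gamma_q G$ and
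$F/\gamma_q F$ have the same Hirsch length for all $q$.

\begin{Lemma} \label{lem:malcev}
The Malcev completion of $G$ is free if and only if $\theta$ kills all the
relators of $G$. In this case, $\theta$ induces the natural morphism from
$G$ to its Malcev completion.
\end{Lemma}
\begin{proof}
If $\theta$ factors through $G$, it induces a left inverse of each
$\iota_c$. Conversely, if the $\iota_c$ are bijective, the morphisms
$\Gamma \to G \to Q_c \to \G^{(c)}$ define a morphism $\Gamma \to \G$. It
sends $x$ to $\exp \xx$ and kills all the relators. By
Proposition~\ref{prop:solution}, it is $\theta$.
\end{proof}

\begin{Theorem} \label{thm:groups}
Given a finite presentation of a group $G$ and a prime $p$, each of the
following properties is decidable:
\begin{enumerate}
\item the Malcev completion of $G$ is free;
\item there is a free group $F'$ such that
$G/\gamma_q G \simeq F'/\gamma_q F'$ for all $q$;
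\item the pro-$p$ completion of $G$ is a free pro-$p$ group.
\end{enumerate}
\end{Theorem}
\begin{proof}
Property~(\textit{i}) is decidable by Lemma~\ref{lem:malcev} and
Theorem~\ref{thm:main}. For the others, choose a morphism
$\psi : F \to G$ inducing an isomorphism from $H_1(F)$ to the quotient of
$H_1(G)$ by its torsion.

Property~(\textit{ii}) holds if and only if~(\textit{i}) holds and
$H_1(G)$ is torsion-free. These conditions are clearly necessary. If they
hold, $\psi$ induces surjections $F/\gamma_q F \to G/\gamma_q G$ between
groups of equal Hirsch length. The kernels are finite, and hence trivial
because $F/\gamma_q F$ is torsion-free.

Property~(\textit{iii}) holds if and only if~(\textit{i}) holds and
$H_1(G)$ has no $p$-torsion. Indeed, the lower central quotients of the
pro-$p$ completion of $G$ are the pro-$p$ completions of the
$G/\gamma_q G$, and their dimensions are the Hirsch lengths of these
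groups. This shows that the conditions are necessary. If they hold, $\psi$
induces surjections between the pro-$p$ completions of $F/\gamma_q F$ and
of $G/\gamma_q G$. The first is torsion-free and the dimensions agree, so
these are isomorphisms, and so is their limit.

Since $H_1(G)$ is computable, the theorem follows.
\end{proof}

\begin{Proposition} \label{prop:parafree}
Every finitely generated parafree group has a solvable word problem.
\end{Proposition}
\begin{proof}
Such a group $G$ is residually nilpotent with torsion-free lower central
quotients, so it embeds in its Malcev completion, which is free.
Lemma~\ref{lem:malcev} does not require finitely many relators. It shows
that a word $w$ is trivial in $G$ if and only if $\theta(w) = 1$, and
Theorem~\ref{thm:main} applies.
\end{proof}

\subsubsection{Milnor invariants}
Let $G$ be the group of a link in the $3$-sphere, and let $F'$ be a free
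group mapped to $G$ by a choice of one meridian per component. We use the
following form of Milnor's theorem~\cite{Mil57}: the Milnor invariants of
length at most $q$ all vanish if and only if the surjection
$F'/\gamma_{q+1}F' \to G/\gamma_{q+1}G$ is bijective.

For a string link, the corresponding morphisms, defined by the meridians
of the initial arcs, are bijective for all $q$. Each longitude therefore
has a Magnus expansion in these meridians, and the Milnor invariants of
the string link are its coefficients~\cite{HL98}.

\begin{Theorem} \label{thm:links}
\leavevmode
\begin{enumerate}
\item Given a diagram of a link, one can decide whether all its Milnor
invariants vanish.
\item There is a computable function $\beta$ with the following property.
If a link has at most $n$ components and a diagram with at most $n$
crossings, and if its Milnor invariants of length at most $\beta(n)$
vanish, then all its Milnor invariants vanish.
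\item Given diagrams of two string links with the same number of strands,
one can decide whether all their Milnor invariants agree.
\end{enumerate}
\end{Theorem}
\begin{proof}
Finitely generated nilpotent groups are Hopfian. By Milnor's theorem, the
invariants of a link all vanish if and only if its group has
Property~(\textit{ii}) of Theorem~\ref{thm:groups}. Applying that theorem
to the Wirtinger presentation gives~(\textit{i}).

There are finitely many diagrams as in~(\textit{ii}), and they can be
listed. Discard those whose invariants all vanish, compute the length of
the first nonzero invariant of each of the others, and take for $\beta(n)$
an upper bound of these lengths.

For~(\textit{iii}), take the union of the two Wirtinger presentations and
identify their initial arcs, which form the set $X$. Let $Y$ be the set of
the other arcs. Each $y \in Y$ begins at a crossing, whose relator $r_y$
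says that $y$ is a conjugate of the preceding arc. The matrix
$\varepsilon(M)$ is thus unitriangular for a suitable order. The solution
$\theta$ factors through the group of each string link, and the Magnus
expansion of a longitude $\ell$ is $\theta(\ell)$ written in the variables
$\exp \xx - 1$. It remains to apply Theorem~\ref{thm:main} to
$\ell^{-1}\ell'$ for each pair of corresponding longitudes.
\end{proof}

\section{Examples} \label{sec:examples}
The examples below illustrate solutions, depths, and positive systems.

\subsection{Nonsingular systems}

\subsubsection{A relation which does not follow from the equations}
\label{sss:ex_hidden}
Let $X := \{a\}$, $Y := \{y\}$, and $r_y := aya^{-1}y^{-2}$. The exponent
sum of $y$ is $-1$, and $\theta(y) = 1$ by uniqueness. However, $y$ is
nontrivial in the Baumslag--Solitar group $\langle a, y \mid r_y \rangle$.
Hence the second search of Theorem~\ref{thm:main} cannot be replaced by an
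enumeration of the consequences of the relators.

\subsubsection{Exponential depth} \label{sss:ex_depth}
Let $X := \{z_1, z_2\}$, $Y := \{z_3, \dots, z_n\}$, and
$r_{z_i} := z_i^{-1} [z_{i-1}, z_{i-2}]$. Here
$\varepsilon(M) = -\mathrm{Id}$. Two linearly independent elements of a
free Lie algebra have a nonzero bracket, so
$\dep(z_i) = \dep(z_{i-1}) + \dep(z_{i-2})$. The depth of $z_n$ is the
$n$-th Fibonacci number. A false relation can thus hold up to a degree
which is exponential in the size of the system.

\subsection{Positive systems}

\subsubsection{Inverting a Jacobian matrix} \label{sss:ex_positive}
Let $X := \{a,b\}$ with $\mathsf{a} < \mathsf{b}$, $Y := \{y\}$, and
$r := r_y := baya^{-1}y^{-2}$. The equation reads $y = b[a,y]$, so that
$\log \theta(y) = \mathsf{b} + [\mathsf{a}, \mathsf{b}] + \cdots$. One
finds
\begin{equation}
    M = ba - ry - r, \qquad [M]_\infty = -[1 + y - ba]_\infty.
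\end{equation}
Let $\B$ have one color, which is initial and terminal, a loop labeled
$ba$ of weight $1$, and a loop labeled $y$ of weight $-1$. This system is
positive, with $W(\B) = \{\mathsf{a}, \mathsf{b}\}$, and
$\mathbf{B} := (-1)\B$ satisfies Proposition~\ref{prop:inverse}. The first
slicing sorts the derivations of $\B$ by the number of uses of the first
loop. The identity $[M]_\infty s_\infty(\mathbf{B}) = 1$ relies on
$\theta(r) = 1$. The set $R$ of a certificate collects relations of this
kind, which in general need not follow from the equations.

\section*{Conclusion and perspectives}
We have shown that the relations of the solution of a nonsingular system
in the Malcev completion of a free group are decidable, and deduced
algorithms for free completions of groups and for Milnor invariants. Three
questions remain.
\smallbreak

The first concerns complexity. The proof gives no estimate for the
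function $\beta$, because the size of the matrix $\mathbf{B}$ depends on
the order of $\G$ in a way that we do not control.
Section~\ref{sss:ex_depth} gives an exponential lower bound for general
systems, and it would be interesting to know whether there is an
exponential upper bound.
\smallbreak

The second is to replace the free group by other groups, beginning with
the groups of closed surfaces. Section~\ref{sec:positive} uses little more
than a computable central filtration, whereas the definition of the
derivatives and Proposition~\ref{prop:upper} use freeness.
\smallbreak

The third concerns grammars. By Proposition~\ref{prop:solution},
Theorem~\ref{thm:main} is a zero test for a class of nonlinear weighted
context-free grammars. A zero test for all of them would decide the
equivalence of unambiguous context-free grammars. Our method does not give
it, since the slices require the labels of the rules to lie in an ordered
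group, and no substitute for this is available for a general grammar.

\end{document}
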